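\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{parrafo}[theorem]{{\!}}
\numberwithin{equation}{theorem}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\calb}{{\mathcal B}}
\newcommand{\calc}{{\mathcal C}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}

\title[Connectedness and ramification]{Connectedness and ramification over regular local rings.}
\author{Claude}
\date{Autonomous unpublished manuscript}

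\begin{document}

\begin{abstract}
We prove the local form of the Fulton--Hansen connectedness theorem over every complete regular local ring with separably closed residue field, including the ramified rings of mixed characteristic. The classical proof restricts a product to its diagonal, and this is not available in the ramified case. We replace it by a tensor product of big Cohen--Macaulay algebras.

As consequences we obtain, in mixed characteristic, the purity of the higher ramification loci of a finite cover, a purity theorem for \'etale covers in terms of the embedding dimension, and Abhyankar's lemma for divisors that have normal crossings only in codimension two.
\end{abstract}

\maketitle
\tableofcontents

\part*{Introduction.}

Fix a complete regular local ring $A$ with separably closed residue field, and two prime ideals $P$ and $Q$. Set
$$\delta=\dim A/P+\dim A/Q-\dim A .$$
Serre proved that every irreducible component of $V(P)\cap V(Q)$ has dimension at least $\delta$ (\cite{Serre}). We are concerned with the way in which these components are attached to each other.

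When $A$ contains a field the answer is well known: {\em the intersection cannot be disconnected by removing a closed set of dimension smaller than $\delta-1$}. Applied to cones, this gives the theorem of Fulton and Hansen on intersections of projective varieties (\cite{FH}). For the local point of view see \cite{Fa1}, \cite{FL} and \cite{BR}. The proof has three steps. Write $A=k[[t_1,\dots,t_n]]$.

\medskip

A) The completed product of $V(P)$ and $V(Q)$ over $k$ is irreducible.

B) The intersection is obtained from this product by restriction to $n$ hypersurfaces, those that define the diagonal.

C) By Grothendieck's theorem (\cite{SGA2}, XIII, 2.1), each restriction lowers the dimension of connectedness by at most one.

\medskip

If $A$ is a power series ring over a discrete valuation ring, there is still a diagonal to work with. Suppose instead that $A$ is {\em ramified}, that is,
$$A=W[[t_1,\dots,t_n]]/\langle p-g\rangle ,\qquad g\in\langle t_1,\dots,t_n\rangle^2,$$
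where $W$ is a Cohen ring and $p\neq0$ in $A$. The diagonal of the product over $W$ now has codimension $n-1$, but it needs $n$ equations. One may view the intersection inside $\Spec W[[t_1,\dots,t_n]]$, but this replaces $\delta$ by $\delta-1$. The applications to ramification depend on the unit that is lost.

The same difficulty arises for the related vanishing theorems in local cohomology. Batavia has extended Faltings' bound on cohomological dimension (\cite{Fa2}) to unramified rings (\cite{Ba}). Scheffelin has proved the second vanishing theorem for ramified rings, and points out that results of Faltings which had been quoted for all regular local rings had no proof in that case (\cite{Sch}). To our knowledge the connectedness theorem has remained open for ramified rings.

\vskip 0.7cm

{\bf Results and plan.} We prove the connectedness theorem with no restriction on the characteristic or on the ramification of $A$.

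Section 1 collects the properties of big Cohen--Macaulay algebras that we need. Their existence, due to Hochster and Huneke in equal characteristic and to Andr\'e in mixed characteristic, is the deep input of the paper.

Section 2 contains the main result, Theorem \ref{main}. Let $B_1,\dots,B_r$ be finite $A$-algebras that are domains, and let $A\to C$ be any local homomorphism to a complete local domain. Then the spectrum of $B_1\otimes_A\cdots\otimes_AB_r\otimes_AC$ is connected in dimension
$$\dim C-\sum_i(\dim A-\dim B_i)-1.$$
The statement above is the case $r=1$, $B_1=A/P$, $C=A/Q$. The proof uses three known ideas. The first is that depth forces connectedness, through the Mayer--Vietoris sequence (\cite{Ha}, \cite{BR}). The second is Hochster's use of big Cohen--Macaulay modules in intersection theorems (\cite{Ho1}). The third is his notion of solid algebra (\cite{Ho2}). We estimate the depth of a {\em derived} tensor product of big Cohen--Macaulay algebras. A disconnection would then produce an idempotent in the ordinary tensor product, and solidity rules this out.

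Section 3 deals with a finite cover $X\to Y$ of an excellent regular scheme by a normal scheme. Theorem \ref{purity} says that every component of the locus where more than $\ell$ sheets come together has codimension at most $\ell$. For $\ell=1$ this is the purity theorem of Zariski and Nagata, which Zelich has recently strengthened in another direction (\cite{Ze}). For varieties over a field, and arbitrary $\ell$, it goes back to Gaffney and Lazarsfeld (\cite{GL}; see also \cite{La}, 3.4).

Section 4 gives two applications to fundamental groups. Let $B$ be a complete local domain with separably closed residue field and embedding codimension $c$. Theorem \ref{simply} shows that the complement of a closed set of codimension at least $c+2$ in $\Spec B$ is simply connected. Theorem \ref{kummer} shows that Abhyankar's lemma needs normal crossings only at the points of codimension two. Over the complex numbers the latter is due to L\^e and Saito (\cite{LS}). It is the local form of Fulton's theorem on nodal curves (\cite{Fu}).

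The deductions in Sections 3 and 4 follow the arguments of \cite{GL}, \cite{FH}, \cite{Ab} and \cite{Fu}. It is Theorem \ref{main} that makes them available in mixed characteristic. Section 5 contains examples.

\section{Big Cohen--Macaulay algebras: depth and solidity.}

We attach to each complete local domain a non-noetherian algebra with three properties: it has maximal depth, its closed fiber is a single point, and it admits non-zero linear forms after base change to any domain. The facts in this section are known, and we include proofs in the form in which they are used.

The maximal ideal of a local ring $B$ is denoted by $\fm_B$. All rings denoted by $A$, $B$ or $C$ are noetherian.

\begin{parrafo}\label{bigcm}
Let $B$ be a complete local domain of dimension $b$. By \cite{HH} and \cite{An}, there is a $B$-algebra $\calb$, with $\fm_B\calb\neq\calb$, on which a system of parameters of $B$ is a regular sequence.

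These conditions persist when $\calb$ is localized at a prime that is minimal over $\fm_B\calb$. So we may assume that
\begin{equation}\label{onept}
\Spec(\calb/\fm_B\calb)\mbox{ is a single point.}
\end{equation}
From now on a {\em big Cohen--Macaulay algebra} is understood to satisfy (\ref{onept}). The regular sequence gives
\begin{equation}\label{depth}
H^i_{\fm_B}(\calb)=0\ \mbox{ for } i\neq b,\qquad H^b_{\fm_B}(\calb)\neq0 .
\end{equation}
\end{parrafo}

\begin{definition}[\cite{Ho2}]
An algebra $R$ over a domain $D$ is {\em solid} if there is a non-zero $D$-linear map $\theta:R\to D$.
\end{definition}

After replacing $\theta$ by $z\mapsto\theta(az)$ for a suitable $a\in R$, we may require that $\theta(1)\neq0$. It follows that a tensor product of solid $D$-algebras is solid. Solidity is also preserved by base change along an inclusion of domains.

\begin{lemma}[Hochster]\label{solid}
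Let $B$ and $\calb$ be as in \ref{bigcm}, and let $B\to D$ be a homomorphism to a domain. Then $\calb\otimes_BD$ is a solid $D$-algebra.
\end{lemma}

\begin{proof}
Let $\omega$ be the Matlis dual of $H^b_{\fm_B}(B)$. It is a finitely generated torsion-free $B$-module of rank one, so it embeds in $B$. The Matlis dual of the non-zero module $H^b_{\fm_B}(\calb)=\calb\otimes_BH^b_{\fm_B}(B)$ is $\Hom_B(\calb,\omega)$. Hence there is a non-zero linear map $\theta:\calb\to B$.

It remains to see that solidity over a complete local domain $B$ is inherited by each quotient $B/P$, with $P$ prime. By induction along a saturated chain of primes we may assume that $P$ has height one. Let $B'$ be the normalization of $B$, which is finite over $B$. Choose a prime $Q\subset B'$ over $P$. It has height one.

Let $a$ be the least value of the valuation $v_Q$ on $\theta(\calb)$. By approximation in the Krull domain $B'$, there is an element $u$ of the fraction field with $v_Q(u)=-a$, and with non-negative value at all other primes of height one. Then $u\theta$ takes values in $B'$, and induces a non-zero map $\calb/P\calb\to B'/Q$. The target is finitely generated and torsion-free over $B/P$, so it embeds in a free module. One of the coordinates is the required linear form.
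\end{proof}

The next lemma is one of the two places where the proof of the main theorem uses regularity. The other is Serre's inequality. A module over a local ring $A$ is called {\em $\fm_A$-torsion} if each element is killed by a power of $\fm_A$.

\begin{lemma}\label{tor}
Let $A$ be a complete regular local ring, let $B$ be a finite $A$-algebra which is a domain, and set $c=\dim A-\dim B$. Let $\calb$ be a big Cohen--Macaulay $B$-algebra.

Let $N$ be a bounded complex of $A$-modules whose cohomology is $\fm_A$-torsion and vanishes in degrees $<a$. Then the cohomology of $\calb\otimes^{\mathbf L}_AN$ is $\fm_A$-torsion and vanishes in degrees $<a-c$.
\end{lemma}

\begin{proof}
Set $n=\dim A$ and $k=A/\fm_A$. Since $\fm_AB$ is $\fm_B$-primary, (\ref{depth}) shows that $H^i_{\fm_A}(\calb)=0$ for $i<n-c$. Therefore $\Ext^i_A(k,\calb)=0$ for $i<n-c$. The Koszul complex on a regular system of parameters is a self-dual resolution of $k$, so
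$$\Tor_j^A(k,\calb)\simeq\Ext_A^{n-j}(k,\calb)=0\qquad\mbox{for } j>c .$$
An $\fm_A$-torsion module $M$ is a filtered union of modules of finite length. Hence $\Tor_j^A(M,\calb)$ is $\fm_A$-torsion, and it vanishes for $j>c$. Apply this to the cohomology modules of $N$, and use the truncation triangles.
\end{proof}

\section{The connectedness theorem.}

In this section we state and prove the main result. For the applications it is convenient to allow excellent henselian rings as well as complete rings. Recall that complete local rings are excellent and henselian. A henselian local ring is {\em strictly henselian} when its residue field is separably closed.

\begin{theorem}\label{main}
Let $A$ be an excellent, strictly henselian, regular local ring. Let $B_1,\dots,B_r$ be finite $A$-algebras that are domains. Let $A\to C$ be a local homomorphism to an excellent henselian local domain. Set
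$$T=B_1\otimes_A\cdots\otimes_AB_r\otimes_AC,$$
$$c_i=\dim A-\dim B_i,\qquad \delta=\dim C-\sum_ic_i .$$
Then:
\begin{enumerate}
\item[(i)] Every irreducible component of $\Spec T$ has dimension at least $\delta$.
\item[(ii)] If $\Spec T$ is the union of two proper closed subsets $Z_1$ and $Z_2$, then
$$\dim(Z_1\cap Z_2)\geq\delta-1 .$$
\end{enumerate}
In particular, the complement in $\Spec T$ of a closed set of dimension at most $\delta-2$ is connected.
\end{theorem}

The maps $A\to B_i$ need not be injective or surjective, and $C$ need not be finite over $A$. Part (i) is a standard consequence of Serre's inequality. Part (ii) is proved in \ref{cut}--\ref{end}.

\begin{parrafo}{\bf Reduction to complete rings.}
Let $k$ be the residue field of $A$. Each $B_i$ is local, with residue field purely inseparable over $k$. So $T$ is a local ring, finite over $C$.

The completion of an excellent henselian local domain is a domain. Indeed, its normalization is finite and local, the completion of the normalization is a normal local ring, and the latter contains the completion of the given ring.

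Thus the completions of $A$, of the $B_i$ and of $C$ satisfy the hypotheses, with the same $\delta$, and their tensor product is $\widehat T$. The morphism $\Spec\widehat T\to\Spec T$ is faithfully flat, and a closed set has the same dimension as its preimage. Hence both assertions descend from $\widehat T$ to $T$.

For the rest of the proof we assume that $A$, the $B_i$ and $C$ are complete. Fix presentations
$$B_i=A[y_i]/\fp_i,$$
where $y_1,\dots,y_r$ are disjoint finite sets of variables, and let $y$ be their union. Then $T$ is a quotient of $C[y]$.
\end{parrafo}

\begin{parrafo}{\bf Proof of (i).}
By \cite{AFH}, Theorem 1.1, the map $A\to C$ factors as $A\to A'\to C$, where $A\to A'$ is flat and local with regular closed fiber, and $A'\to C$ is surjective. So $A'$ is regular. Let $S$ be the local ring of $A'[y]$ at the closed point of $\Spec T$. It is regular, of dimension $\dim A'+|y|$.

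The prime $\fp_i$ has height $|y_i|+c_i$. By flatness, so does every minimal prime of $\fp_iS$. The kernel of $A'\to C$ generates in $S$ a prime of height $\dim A'-\dim C$. The ring $T$ is the quotient of $S$ by the sum of these $r+1$ ideals.

Serre's inequality states that, in a regular local ring, a minimal prime of $P+Q$ has height at most $\hgt P+\hgt Q$, for any primes $P$ and $Q$ (\cite{Serre}, V.B.6). Applying it repeatedly, we find that each component of $\Spec T$ has dimension at least
$$(\dim A'+|y|)-\sum_i(|y_i|+c_i)-(\dim A'-\dim C)=\delta .$$
\end{parrafo}

\begin{parrafo}\label{cut}{\bf Reduction to an isolated point of intersection.}
Suppose that (ii) fails, so that
$$z=\dim(Z_1\cap Z_2)\leq\delta-2 .$$
Both $Z_j$ contain the closed point, so $z\geq 0$. Each $Z_j$ contains an irreducible component of $\Spec T$, since the other set is proper. Hence $\dim Z_j\geq\delta$.

Since $T$ is finite over $C$, there are elements $x_1,\dots,x_z\in\fm_C$ whose only common zero on $Z_1\cap Z_2$ is the closed point. Denote this sequence by $x$, and set $Z_j'=Z_j\cap V(x)$. Then
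\begin{equation}\label{zeta}
Z'_1\cup Z_2'=\Spec T/xT,\qquad Z_1'\cap Z_2'=\{\fm_T\},\qquad\dim Z_j'\geq\delta-z\geq2 .
\end{equation}
Let $I_j\subset C[y]$ be the ideal of $Z_j'$.
\end{parrafo}

\begin{parrafo}\label{complex}{\bf The complex $K$.}
Choose big Cohen--Macaulay algebras $\calb_i$ over $B_i$ and $\calc$ over $C$, as in \ref{bigcm}. Let $F_i$ be a bounded projective resolution of $\calb_i$ over $A[y_i]$, a ring of finite global dimension. The terms of $F_i$ are flat over $A$. Set
$$K=F_1\otimes_A\cdots\otimes_AF_r\otimes_A\bigl(\calc\otimes_C\operatorname{Kos}(x;C)\bigr),$$
where the Koszul complex is placed in degrees $-z,\dots,0$.

This is a bounded complex of $C[y]$-modules, concentrated in non-positive degrees. Its cohomology in degree zero is the commutative ring
$$R=H^0(K)=\calb_1\otimes_A\cdots\otimes_A\calb_r\otimes_A\calc/x\calc .$$
Multiplication by an element of $\fp_i$ is homotopic to zero on $F_i$, and multiplication by $x_j$ is homotopic to zero on the Koszul complex. So all the cohomology of $K$ is supported on $\Spec T/xT$.
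\end{parrafo}

\begin{lemma}\label{vanish}
$H^i_{\fm_C}(K)=0$ for $i<\delta-z$, and in particular for $i=0,1$.
\end{lemma}

\begin{proof}
Set $d=\dim C$ and $H=H^d_{\fm_C}(\calc)$. Local cohomology is computed by tensoring with a \v Cech complex over $C$. So (\ref{depth}) gives
$$\mathbf R\Gamma_{\fm_C}(K)\simeq\calb_1\otimes_A^{\mathbf L}\cdots\otimes_A^{\mathbf L}\calb_r\otimes_A^{\mathbf L}N,\qquad N=H[-d]\otimes_C\operatorname{Kos}(x;C).$$
The complex $N$ lies in degrees $\geq d-z$. Its terms are $\fm_A$-torsion, because $A\to C$ is local. Now apply Lemma \ref{tor} once for each $\calb_i$.
\end{proof}

\begin{lemma}\label{idem}
There are idempotents $e_1,e_2\in R$, with $e_1+e_2=1$, such that $e_j$ is killed by a power of $I_j$.
\end{lemma}

\begin{proof}
Consider the Mayer--Vietoris triangle over $C[y]$,
$$\mathbf R\Gamma_{I_1+I_2}(K)\longrightarrow\mathbf R\Gamma_{I_1}(K)\oplus\mathbf R\Gamma_{I_2}(K)\longrightarrow\mathbf R\Gamma_{I_1\cap I_2}(K).$$
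The cohomology of $K$ is supported on $V(I_1\cap I_2)$, so the last term is $K$. On this support the ideals $I_1+I_2$ and $\fm_CC[y]$ define the same closed set, by (\ref{zeta}). So the first term is $\mathbf R\Gamma_{\fm_C}(K)$. Lemma \ref{vanish} now gives an isomorphism
$$H^0_{I_1}(K)\oplus H^0_{I_2}(K)\stackrel{\sim}{\longrightarrow}R .$$
Let $R_j$ be the image of the $j$-th summand. Each element of $R_j$ is killed by a power of $I_j$.

We claim that $R_j$ is an ideal of $R$. By functoriality, it is stable under every endomorphism of $R$ that is induced by a $C[y]$-linear endomorphism of the complex $K$. Multiplication by an element of $\calc$ is of this kind. So is multiplication by an element of $\calb_i$: it is an $A[y_i]$-linear endomorphism of $\calb_i$, and therefore lifts to $F_i$. These elements generate the ring $R$, which proves the claim.

Thus $R$ is the direct sum of the ideals $R_1$ and $R_2$. The two components of $1$ are the required idempotents.
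\end{proof}

\begin{parrafo}\label{end}{\bf End of the proof of (ii).}
We have
$$R/\fm_CR=(\calb_1/\fm_A\calb_1)\otimes_k\cdots\otimes_k(\calb_r/\fm_A\calb_r)\otimes_k(\calc/\fm_C\calc).$$
By (\ref{onept}), this ring has the same spectrum as a tensor product of field extensions of $k$. As $k$ is separably closed, that spectrum is irreducible. So the only idempotents of $R/\fm_CR$ are $0$ and $1$.

After exchanging the indices if necessary, $e_2\in\fm_CR$. Since $e_2$ is idempotent,
\begin{equation}\label{small}
e_2\in\fm_C^{\,s}R\qquad\mbox{for all } s\geq1 .
\end{equation}
By (\ref{zeta}) there is a prime $\fq\in Z_2'\setminus Z_1'$. Set $D=T/\fq$. This is a noetherian local domain in which $x$ vanishes, and $I_1D\neq0$. The algebra
$$R\otimes_TD=(\calb_1\otimes_{B_1}D)\otimes_D\cdots\otimes_D(\calb_r\otimes_{B_r}D)\otimes_D(\calc\otimes_CD)$$
is solid over $D$, by Lemma \ref{solid}. So there is a $T$-linear map $\theta:R\to D$ with $\theta(1)\neq0$.

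The element $\theta(e_1)$ is killed by a power of the non-zero ideal $I_1D$, so it is zero. By (\ref{small}) and Krull's intersection theorem,
$$\theta(e_2)\in\bigcap_s\fm_D^{\,s}=0 .$$
Hence $\theta(1)=\theta(e_1)+\theta(e_2)=0$. This contradiction proves Theorem \ref{main}. \qed
\end{parrafo}

\section{Finite covers: purity of the higher ramification loci.}

Here $f:X\to Y$ is a finite, surjective, generically separable morphism of integral noetherian schemes. We assume that $X$ is normal, and that $Y$ is regular and excellent. We do not assume that $f$ is flat or tame.

The strict henselizations of the local rings of $Y$ are again excellent (\cite{Gr}), so Theorem \ref{main} applies to them.

\begin{definition}
Fix $x\in X$, and a geometric point over it. The strict henselization $\calo^{sh}_{X,x}$ is a normal domain, finite over $\calo^{sh}_{Y,f(x)}$. The {\em local degree} $e(x)$ is the degree of the extension of their fraction fields. For $\ell\geq0$ set
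$$\operatorname{Ram}_\ell(f)=\{x\in X:\ e(x)>\ell\}.$$
\end{definition}

Thus $\operatorname{Ram}_1(f)$ is the set of points where $f$ is not \'etale. Local degrees are unchanged by passage to a strict henselization.

\begin{parrafo}\label{sheets}{\bf Counting sheets.}
Let $\widetilde X$ be the normalization of $Y$ in a Galois closure of the function field of $X$. There are exactly $N=\deg f$ morphisms $\sigma_1,\dots,\sigma_N:\widetilde X\to X$ over $Y$, all finite and surjective. Let $\Delta_j\subset\widetilde X$ be the closed subscheme on which $\sigma_1$ and $\sigma_j$ agree. We use two elementary facts:

\medskip

a) The graphs of the $\sigma_j$ cover $X\times_Y\widetilde X$.

b) For $w\in\widetilde X$ we have $e(\sigma_1(w))=\#\{j:\ w\in\Delta_j\}$.

\medskip

To check them, let $O$ be a strict henselization of $\widetilde X$ at $w$, and let $A$ be the corresponding strict henselization of $Y$. Then $X\times_Y\Spec A$ is a disjoint union of spectra of normal local domains $B_\alpha$, whose degrees over $A$ add up to $N$.

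The $\sigma_j$ give $N$ distinct $A$-homomorphisms $\prod B_\alpha\to O$. The number of those that factor through $B_\alpha$ is at most the degree of $B_\alpha$, and is therefore equal to it. Each $B_\alpha$ has a single geometric point over the closed point of $A$. So every such point is reached by some $\sigma_j$, which gives a). Moreover, $\sigma_1$ and $\sigma_j$ factor through the same $B_\alpha$ exactly when $w\in\Delta_j$, which gives b).

It follows from b) that $e$ is upper semicontinuous.
\end{parrafo}

\begin{theorem}\label{purity}
Let $f:X\to Y$ be as above.
\begin{enumerate}
\item[(i)] Let $S\subset X$ be an integral closed subscheme with generic point $\eta$. Every irreducible component of $\{x\in S:\ e(x)>e(\eta)\}$ has codimension one in $S$.
\item[(ii)] Every irreducible component of $\operatorname{Ram}_\ell(f)$ has codimension at most $\ell$ in $X$.
\end{enumerate}
\end{theorem}

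\begin{proof}
(i) Let $x$ be the generic point of such a component. Set $A=\calo^{sh}_{Y,f(x)}$ and $B=\calo^{sh}_{X,x}$. Apply \ref{sheets} to $\Spec B\to\Spec A$, and let $\widetilde B$ be the normalization in the Galois closure.

Choose a prime $\fq\subset\widetilde B$ such that $\sigma_1(\fq)$ lies over $\eta$, and set $C=\widetilde B/\fq$. By going-down, $\hgt\fq$ is the codimension of $S$ in $X$. All the local domains involved are catenary, so
$$\dim C=\dim\calo_{S,x}\geq1 .$$

By a), $\Spec(B\otimes_AC)$ is the union of the graphs $\Gamma_j$ of the restrictions of the $\sigma_j$ to $\Spec C$. There are $e(x)$ indices $j$. By b), exactly $e(\eta)$ of them satisfy $\Gamma_j=\Gamma_1$. Let $\Gamma'$ be the union of the remaining graphs. Since $e(x)>e(\eta)$, the sets $\Gamma_1$ and $\Gamma'$ are proper closed subsets that cover $\Spec(B\otimes_AC)$.

Through $\sigma_1$, a non-closed point of $\Spec C$ maps to a proper generization of $x$ in $S$. By the choice of $x$, the local degree there is $e(\eta)$. So b) shows that $\Gamma_1$ and $\Gamma'$ meet only at the closed point.

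Apply Theorem \ref{main} with $r=1$ and $c_1=0$. It gives $0\geq\dim C-1$, and hence $\dim\calo_{S,x}=1$.

(ii) Fix $x\in\operatorname{Ram}_\ell(f)$, and set $S_0=X$. Suppose that $S_j$ is an integral closed subscheme through $x$, of codimension $j$, with generic local degree at least $j+1$. If that degree is at most $\ell$, then it is smaller than $e(x)$, and (i) provides $S_{j+1}\subset S_j$ with the same properties.

The process stops at some $j\leq\ell$, and then $x\in S_j\subset\operatorname{Ram}_\ell(f)$. Take for $x$ the generic point of a component.
\end{proof}

\section{On local fundamental groups.}

We first apply Theorem \ref{main} to the product of a finite morphism with itself. The outcome is a purity theorem for singular local rings, with no assumption on their depth or on the number of their equations.

\begin{proposition}\label{immersion}
Let $A$ be as in Theorem \ref{main}, let $B$ be a finite $A$-algebra which is a domain, and set $c=\dim A-\dim B$. Let $U\subset\Spec A$ be the complement of a non-empty closed set of dimension at most $\dim B-c-2$.

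If $\Spec B\to\Spec A$ is unramified over $U$, then it is a closed immersion over $U$.
\end{proposition}

\begin{proof}
Let $V$ be the preimage of $U$. Theorem \ref{main}, with $B_1=C=B$ and $\delta=\dim B-c$, shows that $V\times_UV$ is connected. The diagonal is non-empty and closed. It is also an open immersion, because $V\to U$ is unramified. So it is an isomorphism, and $V\to U$ is a finite monomorphism, that is, a closed immersion.
\end{proof}

\begin{theorem}\label{simply}
Let $B$ be a complete local domain with separably closed residue field. Let $c$ be the difference between its embedding dimension and its dimension.

If $Z\subset\Spec B$ is closed, of codimension at least $c+2$, then every finite \'etale cover of $\Spec B\setminus Z$ is trivial.
\end{theorem}

\begin{proof}
We may assume that $Z$ is non-empty. By Cohen's theorem, $B$ is a quotient of a complete regular local ring $A$ of dimension $\dim B+c$.

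Let $V$ be a connected finite \'etale cover of $U=\Spec B\setminus Z$, and let $V_0$ be an irreducible component of $V$ with its reduced structure. Then $V_0\to U$ is finite, unramified and surjective. By Zariski's main theorem, it is the restriction over $U$ of a morphism $\Spec B'\to\Spec B$, where $B'$ is a domain finite over $B$.

Since $\dim Z\leq\dim B'-c-2$, Proposition \ref{immersion} applies to $A\to B'$. So $V_0\to U$ is a surjective closed immersion. As $U$ is reduced, it is an isomorphism. Thus $V\to U$ has a section, and $V=U$.
\end{proof}

In mixed characteristic, the ring $A$ in this proof is necessarily ramified when $p\in\fm_B^2$.

\begin{center}{\bf On tame covers.}\end{center}

\begin{parrafo}\label{nc}
Let $A$ be as in Theorem \ref{main}, of dimension $n\geq2$ and with fraction field $L_0$. Let $f_1,\dots,f_s$ be pairwise non-associate prime elements, and set $f=f_1\cdots f_s$.

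We say that $f$ has {\em normal crossings in codimension two} if the following holds for every prime $\fp$ of height two that contains $f$. There is a regular system of parameters $u,v$ of $A_\fp^{sh}$ such that $f$ is a unit times $u$, or a unit times $uv$. The divisors $V(f_i)$ may be singular, and there is no condition at primes of greater height.

We call a finite Galois extension $L$ of $L_0$ {\em tame along $f$} if it defines an \'etale cover of $\Spec A[1/f]$, and is tamely ramified at each prime $\langle f_i\rangle$.

We use the classical lemma of Abhyankar in dimension two (\cite{SGA1}, XIII, 5.2 and 5.3). It says that each local factor of the normalization of $A_\fp^{sh}$ in such a cover is contained in $A_\fp^{sh}[u^{1/m},v^{1/m}]$, for some $m$ invertible in $A_\fp$.
\end{parrafo}

\begin{theorem}\label{kummer}
Assume that $f$ has normal crossings in codimension two, and that $L$ is tame along $f$. Then
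$$L\subset L_0(f_1^{1/m},\dots,f_s^{1/m})$$
for some integer $m$ invertible in $A$. In particular $L$ is abelian over $L_0$.
\end{theorem}

\begin{proof}
Let $B$ be the normalization of $A$ in $L$, and let $G$ be the Galois group.

1) {\em There is only one prime of $B$ over $\langle f_i\rangle$.} Let $C$ be the normalization of $A/\langle f_i\rangle$, and set $T=B\otimes_AC$. Here $\delta=n-1$. By Theorem \ref{main} (i), all components of $\Spec T$ dominate $\Spec C$. So they correspond bijectively to the primes of $B$ over $\langle f_i\rangle$.

Suppose that there is more than one component. By Theorem \ref{main} (ii), two of them meet at a point $t$ that lies over a prime $\fp\subset A$ of height two. Set $A'=A^{sh}_\fp$, with parameters $u,v$ as in \ref{nc}.

Normalization commutes with the base change $A\to A'$. So $C\otimes_AA'$ is one of the rings $A'/\langle u\rangle$ and $A'/\langle v\rangle$, or their product. Hence $T\otimes_AA'$ is a product of rings of the form $B'/uB'$ or $B'/vB'$, where $B'$ is a local factor of $B\otimes_AA'$.

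Each of these rings has irreducible spectrum. Indeed, $V(u)$ and $V(v)$ are irreducible in $\Spec A'[u^{1/m},v^{1/m}]$, and this scheme maps onto $\Spec B'$. By faithful flatness, the local ring of $T$ at $t$ has only one minimal prime. This is a contradiction.

2) {\em $G$ is abelian, of exponent invertible in $A$.} Let $P_i$ be the prime of $B$ over $\langle f_i\rangle$, and let $G_i$ be its inertia group. This group is cyclic by tameness, and it is normal in $G$ by 1).

Let $\fp\subset A$ be a prime of height two that contains $f_i$, and let $Q\subset B$ lie over it. By going-down and 1), $Q$ contains $P_i$. So $G_i$ lies in the inertia group of $Q$. By Abhyankar's lemma the latter is abelian, of order invertible in $A_\fp$.

Any two non-units of $A$ lie in a common prime of height two. Applying this to $f_i$ and $f_j$, we see that $G_i$ and $G_j$ commute. If the residue characteristic is $p>0$, apply it to $f_i$ and $p$. It follows that the order of $G_i$ is prime to $p$.

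The $G_i$ therefore generate a normal abelian subgroup $G'$, whose exponent $m$ is invertible in $A$. The normal local ring $B^{G'}$ is \'etale over $A$ in codimension one. By Theorem \ref{purity} with $\ell=1$, its local degree at the closed point is one. So $B^{G'}=A$, and $G=G'$.

3) The ring $A$ contains the $m$-th roots of unity. By Kummer theory, $L$ is generated by $m$-th roots of elements of $L_0$. The valuation of each of these elements is divisible by $m$ at all primes of height one other than the $\langle f_i\rangle$. The theorem follows, since $A$ is factorial and its units are $m$-th powers.
\end{proof}

The following consequence extends the Abhyankar--Jung theorem to discriminants that need not be monomials in a regular system of parameters.

\begin{corollary}
Let $F(Z)\in A[Z]$ be monic of degree $b$, with $b!$ invertible in $A$. Assume that its discriminant is a unit times a product of powers of $f_1,\dots,f_s$, and that $f$ has normal crossings in codimension two. Then $F$ splits into linear factors over $A[f_1^{1/m},\dots,f_s^{1/m}]$, for some $m$ invertible in $A$.
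\end{corollary}

\begin{proof}
The splitting field of $F$ is tame along $f$, because the order of its Galois group divides $b!$. Take $m$ as in Theorem \ref{kummer}. The ring
$$A[T_1,\dots,T_s]/\langle T_1^m-f_1,\dots,T_s^m-f_s\rangle$$
is local, finite free over $A$, and regular in codimension one. So it is a normal domain. It contains the roots of $F$, since they are integral over $A$ and lie in its fraction field.
\end{proof}

\section{Sharpness of the bounds. Examples.}

In the examples $A$ is complete and regular, with algebraically closed residue field $k$, and $t_1,\dots,t_n$ is a regular system of parameters.

\begin{example}
The bound in Theorem \ref{main} is attained in every such ring with $n\geq3$. Take $P=\langle t_1\rangle$ and $Q=\langle t_1-t_2t_3\rangle$, so that $\delta=n-2$. The intersection has the two components $V(t_1,t_2)$ and $V(t_1,t_3)$, which meet in dimension $\delta-1$.
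\end{example}

\begin{example}
Theorem \ref{main} fails over hypersurface singularities. Assume that $k$ does not have characteristic two. Set $B=k[[u,v]]$ and $A_0=k[[u^2,uv,v^2]]$, so that $\delta=2$ for $B\otimes_{A_0}B$. The spectrum of this ring is the union of the graphs of $\pm1$, and they meet only at the closed point.

The same cover shows that $c+2$ cannot be replaced by $c+1$ in Theorem \ref{simply}.
\end{example}

\begin{example}
Fix $2\leq b\leq n$, and set
$$F(Z)=Z^b+t_1Z^{b-1}+\dots+t_b,\qquad B=A[Z]/\langle F\rangle .$$
The ring $B$ is regular, with parameters $Z$ and the $t_i$, $i\neq b$. The local degree at a point is the multiplicity of $Z$ as a root of $F$ over the residue field.

Write $F(Z+T)=\sum_jF_j(Z)T^j$. Then $\operatorname{Ram}_\ell$ is defined in $\Spec B$ by $F_1,\dots,F_\ell$. For $1\leq j<b$ we have $F_j\equiv t_{b-j}$ modulo $Z$. So $\operatorname{Ram}_\ell$ has codimension exactly $\ell$ for each $\ell<b$, and Theorem \ref{purity} is sharp in every characteristic.
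\end{example}

\begin{example}
Let $k$ have characteristic $p$, let $W$ be its ring of Witt vectors, and set
$$A=W[[x,y,z]]/\langle p-xyz(x+y+z)\rangle .$$
This is a ramified regular local ring of dimension three. Its special fiber has four components through the closed point, so it is not a divisor with normal crossings.

However, any three of the elements $x$, $y$, $z$, $x+y+z$ form a regular system of parameters. So their product has normal crossings in codimension two. By Theorem \ref{kummer}, every connected Galois \'etale cover of $\Spec A[1/p]$ that is tame at the generic points of the special fiber is dominated by
$$\Spec A[1/p][x^{1/m},y^{1/m},z^{1/m},(x+y+z)^{1/m}]$$
for some $m$ prime to $p$.
\end{example}

\begin{thebibliography}{SGA2}

\bibitem[Ab]{Ab} S. Abhyankar, {\em Tame coverings and fundamental groups of algebraic varieties, I}, Amer. J. Math. 81 (1959), 46--94.

\bibitem[An]{An} Y. Andr\'e, {\em La conjecture du facteur direct}, Publ. Math. IH\'ES 127 (2018), 71--93.

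\bibitem[AFH]{AFH} L. Avramov, H.-B. Foxby, B. Herzog, {\em Structure of local homomorphisms}, J. Algebra 164 (1994), 124--145.

\bibitem[Ba]{Ba} M. Batavia, {\em Vanishing of local cohomology in unramified mixed characteristic}, arXiv:2602.22191.

\bibitem[BR]{BR} M. Brodmann, J. Rung, {\em Local cohomology and the connectedness dimension in algebraic varieties}, Comment. Math. Helv. 61 (1986), 481--490.

\bibitem[Fa1]{Fa1} G. Faltings, {\em A contribution to the theory of formal meromorphic functions}, Nagoya Math. J. 77 (1980), 99--106.

\bibitem[Fa2]{Fa2} G. Faltings, {\em \"Uber lokale Kohomologiegruppen hoher Ordnung}, J. Reine Angew. Math. 313 (1980), 43--51.

\bibitem[Fu]{Fu} W. Fulton, {\em On the fundamental group of the complement of a node curve}, Ann. of Math. 111 (1980), 407--409.

\bibitem[FH]{FH} W. Fulton, J. Hansen, {\em A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings}, Ann. of Math. 110 (1979), 159--166.

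\bibitem[FL]{FL} W. Fulton, R. Lazarsfeld, {\em Connectivity and its applications in algebraic geometry}, Lecture Notes in Math. 862, Springer, 1981, 26--92.

\bibitem[GL]{GL} T. Gaffney, R. Lazarsfeld, {\em On the ramification of branched coverings of $\mathbb P^n$}, Invent. Math. 59 (1980), 53--58.

\bibitem[Gr]{Gr} S. Greco, {\em Two theorems on excellent rings}, Nagoya Math. J. 60 (1976), 139--149.

\bibitem[SGA1]{SGA1} A. Grothendieck, {\em Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[SGA2]{SGA2} A. Grothendieck, {\em Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Ha]{Ha} R. Hartshorne, {\em Complete intersections and connectedness}, Amer. J. Math. 84 (1962), 497--508.

\bibitem[Ho1]{Ho1} M. Hochster, {\em Topics in the homological theory of modules over commutative rings}, CBMS Regional Conf. Ser. in Math. 24, Amer. Math. Soc., 1975.

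\bibitem[Ho2]{Ho2} M. Hochster, {\em Solid closure}, Contemp. Math. 159 (1994), 103--172.

\bibitem[HH]{HH} M. Hochster, C. Huneke, {\em Infinite integral extensions and big Cohen--Macaulay algebras}, Ann. of Math. 135 (1992), 53--89.

\bibitem[La]{La} R. Lazarsfeld, {\em Positivity in algebraic geometry, I}, Springer, 2004.

\bibitem[LS]{LS} L\^e D. T., K. Saito, {\em The local $\pi_1$ of the complement of a hypersurface with normal crossings in codimension 1 is abelian}, Ark. Mat. 22 (1984), 1--24.

\bibitem[Sch]{Sch} A. Scheffelin, {\em The second vanishing theorem in ramified mixed characteristic}, arXiv:2606.26867.

\bibitem[Se]{Serre} J.-P. Serre, {\em Local algebra}, Springer, 2000.

\bibitem[Ze]{Ze} I. Zelich, {\em Affineness of the maximal \'etale locus}, arXiv:2603.17760.

\end{thebibliography}

\end{document}
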